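\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{The Bondal--Orlov Localization Conjecture Fails for Fourfolds}
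\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge4$ and every field of characteristic zero, we construct a projective variety $X$ of dimension $n$ with a single singular point, which is rational, such that for every resolution $p:Y\to X$ the functor
\[
D^b(Y)/\Ker(Rp_*)\longrightarrow D^b(X)
\]
is neither faithful nor full. Since the Bondal--Orlov localization conjecture is known for threefolds, it holds in dimension $n$ exactly when $n\le3$. We also show, over every field, that the relative localization theorem of Shen and Sun does not extend from cohomological dimension two to cohomological dimension three.
\end{abstract}

\tableofcontents

\section{Introduction}

The following conjecture goes back to the 2002 ICM address of Bondal and Orlov.

\begin{conj}[{\cite[Section~5]{BO02}, \cite[Conjecture~1.9]{Efi20}}]\label{conj}
If $p:Y\to X$ is a resolution of a variety with rational singularities over a field of characteristic zero, then the functor
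\[
\overline{Rp_*}:D^b(Y)/\Ker(Rp_*)\longrightarrow D^b(X)
\]
induced by derived pushforward is an equivalence.
\end{conj}

One group of known results bounds the fibers of a morphism $p$ with $Rp_*\cO_Y\simeq\cO_X$. Bondal, Kapranov, and Schechtman treated one-dimensional fibers \cite[Theorem~2.14]{BKS18}. Shen and Sun showed that $\overline{Rp_*}$ is an equivalence if $p$ is projective, $X$ has the resolution property, and $R^ip_*=0$ for $i>2$. This gives the conjecture for projective resolutions of quasi-projective threefolds \cite{SS26}. Lank extended their theorem to all proper morphisms of noetherian algebraic spaces with fibers of dimension at most two \cite[Theorem~1.4]{Lan26}.

A second group restricts the singularities. It includes Efimov's theorem on certain blow-ups with smooth center \cite[Theorem~1.10]{Efi20}, the case of quotient singularities due to Pavi\'c and Shinder \cite[Theorem~2.30]{PS21}, and Lank's theorem for singularities of klt type \cite[Corollary~1.3]{Lan26}. For arbitrary rational singularities, Mauri and Shinder showed that $D^b(X)$ is generated by the image of $Rp_*$ \cite[Theorem~1.2]{MS23}.

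We show that the conjecture is false in the first dimension not covered by these results, and in all higher dimensions.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic zero and let $n\ge4$. There is a normal projective variety $X$ of dimension $n$ over $k$ such that
\begin{enumerate}
\item $X$ has exactly one singular point;
\item $X$ has rational singularities;
\item for every resolution $p:Y\to X$, the functor $\overline{Rp_*}$ is neither faithful nor full.
\end{enumerate}
\end{theorem}

The variety $X$ is built from a relative example, which exists in every characteristic. It shows that the bound on the cohomological dimension in \cite{SS26} is optimal.

\begin{theorem}\label{thm:relative}
Let $k$ be any field and let $X=\operatorname{Spec}k[\eta_1,\eta_2]/(\eta_1,\eta_2)^2$. There is a projective morphism $p:Z\to X$ with $\dim Z=3$ and $\cO_X\xrightarrow{\sim}Rp_*\cO_Z$ such that $\overline{Rp_*}$ is neither faithful nor full.
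\end{theorem}

Together with the positive results of Shen--Sun and Lank, this determines the exact range of both statements.

\begin{corollary}\label{cor}
Conjecture~\ref{conj} holds for all varieties of dimension $n$ if and only if $n\le3$. Over any given field, $\overline{Rp_*}$ is an equivalence for all proper morphisms $p:Y\to X$ of noetherian schemes with $\cO_X\xrightarrow{\sim}Rp_*\cO_Y$ and fibers of dimension at most $d$ if and only if $d\le2$.
\end{corollary}

The idea is to deform the functor $R\Gamma$ over a noncommutative graded local algebra $\Lambda$. By Nakayama's lemma, the deformed functor kills every bounded coherent complex killed by $R\Gamma$. However, $\Lambda$ contains a nonzero element $x$ lying in all powers of its maximal ideal, and $x$ detects a morphism killed by $R\Gamma$. We construct such a deformation on a square-zero thickening $Z$ of a threefold. The singularities of $Z$ are mild enough that $Z$ can be replaced by a divisor in a smooth fourfold, which we then modify and contract.

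Several ingredients have earlier sources. The algebra $\Lambda$ is a graded variant of S\k{a}siada's ring, in which $x=yx^2y$ with $x\ne0$ \cite{SC67}. Nakayama's lemma plays a similar role in Keller's counterexample to the generalized smashing conjecture \cite{Kel94}. Twisted \v Cech complexes are those of Toledo and Tong \cite{TT78}. The passage from $Z$ to a singular point adapts constructions of Koll\'ar \cite[Proposition~4]{Kol11}, \cite[Section~3]{Kol14}.

\subsection{Notation}

For a noetherian scheme $X$, we put $D^b(X)=D^b(\operatorname{Coh}X)$, and $\Ker(Rp_*)\subset D^b(Y)$ consists of the objects with zero pushforward. We write $D^{\le a}$, $D^{\ge a}$, $\tau_{\rm std}^{<a}$, $\tau_{\rm std}^{\ge a}$ for the standard $t$-structure and its truncations. Pushforwards along closed immersions are often omitted. Gradings are by $\mathbb Z$, and tensor products of graded objects obey the Koszul sign rule. The field $k$ is arbitrary in Sections~\ref{sec:prelim} and~\ref{sec:obstruction}.

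\subsection{AI disclosure}

The arguments and the text of this paper were produced by an AI system.

\section{Preliminaries}\label{sec:prelim}

This section sets up twisted \v Cech complexes and records a lemma on lifting morphisms.

Let $Z$ be a proper $k$-scheme with a finite, totally ordered, affine open cover $(U_i)$. For a sheaf $F$ on $Z$, let
\[
C^q(F)=\prod_{i_0<\dots<i_q}F(U_{i_0}\cap\dots\cap U_{i_q}),
\]
with the \v Cech differential $d$. The cup product makes $C(\cO_Z)$ an associative dg algebra. For a complex $G$ of $\cO_Z$-modules, the total complex $C(G)$ is a left dg module over it. We use the same cover on all nilpotent thickenings of $Z$.

If $\fg$ is a sheaf of graded algebras, not necessarily unital, then $C(\fg)$ has a \v Cech degree and a total degree. The component of $c\in C(\fg)$ of \v Cech degree $q$ is written $c_q$. An element $\tau$ of total degree one has \emph{curvature} $\kappa(\tau)=d\tau+\tau^2$, and
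\begin{equation}\label{eq:bianchi}
d\kappa(\tau)=\kappa(\tau)\tau-\tau\kappa(\tau).
\end{equation}

\begin{lemma}\label{lem:correct}
Let $\fb\supset\fb'\supset\fb^2$ be homogeneous two-sided ideals of $\fg$, quasi-coherent on some nilpotent thickening of $Z$. Let $\tau\in C(\fg)$ have total degree one, and suppose that $\tau_0$ and $\tau_1$ act by zero on $C(\fb/\fb')$ from both sides. Let $s\ge1$, and assume that
\begin{enumerate}
\item $\kappa(\tau)\in C^{\ge s}(\fb)+C(\fb')$;
\item $H^q(\fb/\fb')=0$ for $q>s$.
\end{enumerate}
Then $\kappa(\tau)_s$ is a cocycle modulo $\fb'$. If its class in $H^s(\fb/\fb')$ vanishes, there is $b\in C^{\ge s-1}(\fb)$ of total degree one with $\kappa(\tau-b)\in C(\fb')$.
\end{lemma}

\begin{proof}
On $C(\fb/\fb')=C(\fb)/C(\fb')$, multiplication by $\tau$ raises the \v Cech degree by at least two. So \eqref{eq:bianchi} gives the first assertion. Choose $b\in C^{s-1}(\fb)$ with $db\equiv\kappa(\tau)_s$ modulo $\fb'$. Then
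\[
\kappa(\tau-b)=\kappa(\tau)-db-\tau b-b\tau+b^2\in C^{\ge s+1}(\fb)+C(\fb').
\]
Since $\fb^2\subset\fb'$, we can repeat the argument with $\tau-b$ and $s+1$. The process stops because the cover is finite.
\end{proof}

\begin{definition}
An augmented graded $k$-algebra $\Lambda$, with augmentation ideal $\fm$, is \emph{local} if a degree zero endomorphism of a finitely generated free graded $\Lambda$-module is invertible whenever it is the identity modulo $\fm$. For such $\Lambda$, a \emph{twisting cochain} on $Z$ is an element $\tau\in C(\cO_Z)\otimes\fm$ of total degree one such that $\kappa(\tau)=0$ and such that $\tau_0,\tau_1$ vanish on $Z_{\rm red}$.
\end{definition}

For a twisting cochain $\tau$ and a bounded complex $G$ of coherent sheaves, we obtain a complex
\[
\Phi_\tau(G)=\bigl(C(G)\otimes\Lambda,\ d+\tau\bigr).
\]

\begin{proposition}\label{prop:nakayama}
If $R\Gamma(Z,G)=0$, then $\Phi_\tau(G)$ is acyclic. In particular, $\Phi_\tau$ induces an exact functor $D^b(Z)\to D(k)$, and this functor kills $\Ker(R\Gamma)$.
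\end{proposition}

\begin{proof}
Filter $G$ by the powers of the nilradical. Split the resulting finite filtration of $V=C(G)$ as a filtration of graded vector spaces, so that $V\cong C(\operatorname{gr}G)$. Let $d_0$ be the differential of $C(\operatorname{gr}G)$. Its cohomology $H$ is finite-dimensional, as $Z$ is proper. Choose a deformation retraction of $(V,d_0)$ onto $H$ which respects each graded piece of the filtration, and let $s$ be its homotopy.

Put $\delta=d-d_0+\tau$. This is a right $\Lambda$-linear operator on $V\otimes\Lambda$ preserving the filtration. The operators $d-d_0$, $\tau_0$, and $\tau_1$ vanish on the graded pieces. Hence on each graded piece $s\delta$ raises the degree in $V$ by at least one. As $V$ is bounded, $s\delta$ is nilpotent.

The homological perturbation lemma \cite{Cra04} now gives a $\Lambda$-linear differential $\partial$ on $H\otimes\Lambda$ and a $\Lambda$-linear homotopy equivalence $\Phi_\tau(G)\simeq(H\otimes\Lambda,\partial)$. Modulo $\fm$, the latter complex is homotopy equivalent to the acyclic complex $C(G)$, so it has a contracting homotopy $\sigma:H\to H$. The null-homotopic chain map $\partial\sigma+\sigma\partial$ of $H\otimes\Lambda$ is the identity modulo $\fm$, and is therefore invertible. Thus $\Phi_\tau(G)$ is acyclic. The last assertion follows because $\Phi_\tau$ commutes with shifts and cones.
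\end{proof}

\begin{lemma}\label{lem:morphism}
Let $q:\wt Z\to Z$ be a proper morphism of noetherian schemes with $\cO_Z\xrightarrow{\sim}Rq_*\cO_{\wt Z}$. For every morphism $\varphi:F\to G$ in $D^b(Z)$, there is a morphism $\wt\varphi$ in $D^b(\wt Z)$ such that $Rq_*\wt\varphi$ is isomorphic to the direct sum of $\varphi$ and a zero morphism.
\end{lemma}

\begin{proof}
Suppose that $F,G\in D^{\ge a}$ and that $R^iq_*=0$ for $i>e$. Let
\[
\wt\varphi:\wt F=\tau_{\rm std}^{\ge a-2e}Lq^*F\longrightarrow\wt G=\tau_{\rm std}^{\ge a-e}Lq^*G
\]
be induced by $\varphi$. The projection formula gives a triangle
\[
Rq_*\tau_{\rm std}^{<a-e}Lq^*G\longrightarrow G\longrightarrow Rq_*\wt G.
\]
Its first term lies in $D^{\le a-1}$, so its first map is zero and $Rq_*\wt G\simeq G\oplus G'$. In the same way, $Rq_*\wt F\simeq F\oplus F'$ with $F'\in D^{\le a-e-2}$. The map $Rq_*\wt\varphi$ vanishes on $F'$, because $Rq_*\wt G\in D^{\ge a-e}$. By naturality, it equals $(\varphi,0)$ on $F$.
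\end{proof}

\section{The Obstruction Argument}\label{sec:obstruction}

\subsection{The coefficient algebra}

\begin{proposition}\label{prop:algebra}
There is a local graded $k$-algebra $\Lambda$ with elements $x\in\Lambda^{-1}$ and $y_1,y_2\in\Lambda^1$ such that, with $y=y_1+y_2$,
\begin{equation}\label{eq:relations}
y_1^2=y_2^2=0,\qquad x=x^2y-yx^2,\qquad x\ne0.
\end{equation}
\end{proposition}

\begin{proof}
Let $A^j$ be the degree $j$ part of $k\langle x,y_1,y_2\rangle/(y_1^2,y_2^2)$, completed with respect to word length. The algebra $A=\bigoplus_jA^j$ is local, since the required inverses are given by geometric series. Put
\[
\rho=x-x^2y+yx^2,\qquad\Lambda=A/A\rho A,
\]
where $A\rho A$ consists of \emph{finite} sums $\sum a_i\rho b_i$. Then $\Lambda$ is local. To prove $x\notin A\rho A$, it suffices to find matrix representations of $A$ over fields in which $\rho$ has rank two and $x$ has arbitrarily large rank.

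Let $K=k(\lambda_1,\dots,\lambda_r)$ be a rational function field. The form $\langle v,w\rangle=\sum\lambda_iv_iw_i$ is anisotropic on $K^r$: for nonzero polynomials $v_i$, the leading monomials of the $\lambda_iv_i^2$ are distinct. Looking at lowest order terms, it is also anisotropic on $K((t))^r$. Write $*$ for the adjoint. Let $\mathsf s$ be the nilpotent shift $e_i\mapsto e_{i+1}$, let $\mathsf e$ be the projection onto the first coordinate, and put $\mathsf y=t(\mathsf s-\mathsf s^*)$. By successive approximation, the equation
\begin{equation}\label{eq:matrix}
\mathsf x=t\mathsf e+\mathsf x^2\mathsf y-\mathsf y\mathsf x^2
\end{equation}
has a unique solution $\mathsf x\in t\operatorname{Mat}_r(K[[t]])$. Since $\mathsf e^*=\mathsf e$ and $\mathsf y^*=-\mathsf y$, uniqueness gives $\mathsf x^*=\mathsf x$.

We claim that $\mathsf x$ is invertible over $K((t))$. Let $v\in\ker\mathsf x$. Then \eqref{eq:matrix} gives $0=\langle v,\mathsf xv\rangle=t\lambda_1v_1^2$, so $v_1=0$. Applying \eqref{eq:matrix} to $v$ now gives $\mathsf x^2\mathsf yv=0$. Hence $\langle\mathsf{xy}v,\mathsf{xy}v\rangle=0$, and $\mathsf yv\in\ker\mathsf x$. So $\ker\mathsf x$ is stable under $\mathsf y$ and lies in $\{v_1=0\}$. If the first nonzero coordinate of a vector $v$ is in position $i>1$, that of $\mathsf yv$ is in position $i-1$. Therefore $\ker\mathsf x=0$.

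As $\mathsf x$ and $\mathsf y$ are divisible by $t$, the assignment
\[
x\mapsto\begin{pmatrix}0&\mathsf x\\ \mathsf x&0\end{pmatrix},\qquad
y_1\mapsto\begin{pmatrix}0&\mathsf y\\0&0\end{pmatrix},\qquad
y_2\mapsto\begin{pmatrix}0&0\\ \mathsf y&0\end{pmatrix}
\]
defines a representation of $A$. In it $x$ has rank $2r$, while $\rho$ has rank two by \eqref{eq:matrix}.
\end{proof}

We fix this algebra from now on. For $i=1,2$, let $\Lambda_i\subset\fm$ be the non-unital subalgebra generated by $y_i$ and $\Lambda^{<0}$. Two factors $y_i$ cannot be adjacent in a nonzero product of these generators, so
\begin{equation}\label{eq:degree}
\Lambda_i\subset\Lambda^{\le1}.
\end{equation}

\subsection{The three-dimensional scheme}

Consider the hypersurface $v_1v_2(v_1+v_2)=0$ in the total space of $\cO_{\PP^1}(2)^{\oplus2}$, where $v_1,v_2$ are the fiber coordinates. Let $W$ be its closure in the fiberwise projective completion. It consists of three Hirzebruch surfaces $\mathbb F_2$ meeting along the zero section, and is smooth elsewhere. Let $D\cong\PP^1$ be the section at infinity of one component, so that $\cO_W(D)|_D\cong\cO_D(-2)$. Scaling the fibers gives the Euler derivation $\theta$ of $\cO_W$, with $\theta(v_i)=v_i$. The scaling fixes $D$ pointwise, so $\theta$ takes values in $\cO_W(-D)$.

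\begin{lemma}\label{lem:W}
We have $R\Gamma(\cO_W)\simeq k\oplus k[-2]$ and $R\Gamma(\cO_W(D))\simeq k$. The derivation $\theta$ acts as the identity on $H^2(\cO_W)$.
\end{lemma}

\begin{proof}
Let $W'$ be obtained by gluing the three components transversally along the zero section. Then $R\Gamma(\cO_{W'})\simeq k$. The inclusion $\cO_W\subset\cO_{W'}$ is an equality except in weight one for the scaling, where it is $\cO_{\PP^1}(-2)^{\oplus2}\subset\cO_{\PP^1}(-2)^{\oplus3}$. Its cokernel is thus $\cO_{\PP^1}(-2)$, with $\theta$ acting as the identity. This proves the assertions on $\cO_W$.

Each fiber of $W\to\PP^1$ is a reduced plane cubic, which $D$ meets in a smooth point. The restriction of $\cO_W(D)$ to it has $h^0=1$ and $h^1=0$. Hence the derived pushforward of $\cO_W(D)$ to $\PP^1$ is $\cO_{\PP^1}$, generated by the section $1$.
\end{proof}

Pull back the Euler sequence $0\to\cO_D(-2)\to\cO_D(-1)^{\oplus2}\to\cO_D\to0$ along $\cO_W\to\cO_D$. The resulting sheaf $\cG$ fits into exact sequences
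\[
0\to\cO_D(-2)\to\cG\to\cO_W\to0,\qquad
0\to\cO_W(-D)\to\cG\to\cO_D(-1)^{\oplus2}\to0.
\]
The second shows that $R\Gamma(\cG)\simeq k[-2]$, that $H^2(\cG)\to H^2(\cO_W)$ is bijective, and that $\theta$ lifts to a derivation $\wt\theta:\cO_W\to\cG$. Let $\lambda$ be the composite $\cO_W(D)\to\cO_D(-2)\to\cG$. Its kernel is $\cO_W$.

Let $T=T_1\cup\dots\cup T_5$ be a nodal chain of five projective lines, with dualizing sheaf $\omega_T$. Its ends are $L_1=T_1$ and $L_2=T_5$. Choose $k$-points $c_i\in L_i$ which are smooth on $T$. Put $B=T\times W$, and let $\iota_i:W\to B$ be the fiber over $c_i$. Define a coherent sheaf on $B$ by
\[
\cN=\Bigl\{(s,n_1,n_2)\in\bigl(\omega_T(c_1+c_2)\boxtimes\cG\bigr)\oplus\bigoplus_{i=1}^2\iota_{i*}\cO_W(D)\ \Bigm|\ \operatorname{res}_{c_i}s=\lambda(n_i)\text{ for }i=1,2\Bigr\}.
\]
The map $\cG\to\cO_W$ kills the image of $\lambda$, so it induces a surjection $\pi:\cN\to\omega_T\boxtimes\cO_W$. Let $\cN_i\subset\cN$ be the subsheaf where $s\in\omega_{L_i}(c_i)\boxtimes\cG$ and $n_j=0$ for $j\ne i$. It is supported on $L_i\times W$. Finally, let $S\subset B$ be the reduced Cartier divisor $(T\times D)\cup(\{c_1,c_2\}\times W)$.

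\begin{lemma}\label{lem:N}
We have $R\Gamma(\cN)\simeq k^2\oplus k[-3]$ and $R\Gamma(\cN_i)\simeq k\oplus k[-3]$. The map $H^3(\pi)$ is bijective. Locally on $B$, the sheaf $\cN$ is isomorphic to $\cO_B\oplus\cO_S$.
\end{lemma}

\begin{proof}
The statements on cohomology follow from the K\"unneth formula, the exact sequence
\[
0\to\omega_T\boxtimes\cG\to\cN\to\bigoplus_i\iota_{i*}\cO_W(D)\to0,
\]
and its analogue for $\cN_i$. The target of $\pi$ is invertible, so $\pi$ splits locally. Its kernel is the invertible sheaf on $S$ obtained by gluing $\omega_T(c_1+c_2)\boxtimes\cO_D(-2)$ to the two copies of $\cO_W(D)$ along the curves $\{c_i\}\times D$.
\end{proof}

Cover $T$ by two affine opens $V_0,V_1$, and let $\gamma\in\omega_T(V_0\cap V_1)$ represent a generator of $H^1(\omega_T)$. Extend $\wt\theta$ to an $\cO_T$-linear derivation $\cO_B\to\cO_T\boxtimes\cG$. Glue the trivial square-zero extensions $\cO_B\oplus\cN$ on $V_0\times W$ and $V_1\times W$ by the automorphism
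\[
(b,n)\longmapsto\bigl(b,\ n+\gamma\,\wt\theta(b)\bigr).
\]
From now on, $Z$ denotes the resulting scheme. It has $Z_{\rm red}=B$, and there is an exact sequence
\begin{equation}\label{eq:Z}
0\to\cN\to\cO_Z\to\cO_B\to0,\qquad\cN^2=0.
\end{equation}

\begin{lemma}\label{lem:Z}
The connecting map $H^2(\cO_B)\to H^3(\cN)$ is bijective. The scheme $Z$ is projective, $H^i(\cO_Z)=0$ for $i>0$, and $H^0(\cO_Z)\cong k[\eta_1,\eta_2]/(\eta_1,\eta_2)^2$.
\end{lemma}

\begin{proof}
We have $R\Gamma(\cO_B)=R\Gamma(\cO_W)$. The sequence \eqref{eq:Z} is split over $V_0\times W$ and over $V_1\times W$, and the splittings differ by $\gamma\wt\theta$. Hence the connecting map, followed by $H^3(\pi)$, sends $c\in H^2(\cO_W)$ to $\pm[\gamma]\otimes\theta(c)\in H^1(\omega_T)\otimes H^2(\cO_W)$. It is bijective by Lemmas~\ref{lem:W} and~\ref{lem:N}, and the long exact sequence gives the cohomology of $\cO_Z$. Since $H^2(\cN)=0$, an ample line bundle on $B$ lifts to $Z$.
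\end{proof}

\subsection{The twisting cochain}

Cover $W$ by three affine opens $W_0,W_1,W_2$. We use the cover of $B$ by the six sets $V_i\times W_j$, ordered lexicographically by $(j,i)$. The map $(j,i)\mapsto j$ preserves the order, so pullback of cochains from $W$ to $B$ respects cup products.

Fix a $k$-point $w\in W$, with ideal sheaf $\cI_w\subset\cO_W$. By Lemma~\ref{lem:W}, $R\Gamma(\cI_w)\simeq k[-2]$ and $H^2(\cI_w)=H^2(\cO_W)$. Represent a generator by a cocycle on $W$ with values in $\cI_w$, and let $\xi\in C^2(\cO_B)$ be its pullback. As $W$ has only three charts, $\xi^2=0$.

Let $\eta_i\in H^0(\cN_i)$ be the section with $s=0$ and $n_i=1$. It commutes with $\xi$. Since $H^2(\cN_i)=0$, we can choose $\alpha_i\in C^1(\cN_i)$ with
\[
d\alpha_i=\xi\eta_i.
\]

\begin{lemma}\label{lem:massey}
The cochains $\xi\alpha_i$ and $\alpha_i\xi$ are cocycles, and they have the same nonzero class in $H^3(\cN)$.
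\end{lemma}

\begin{proof}
They are cocycles because $\xi^2=0$. Let $\cK_i$ be the kernel of the surjection $\pi:\cN_i\to\omega_{L_i}\boxtimes\cO_W$. There is an exact sequence
\[
0\to\iota_{i*}\cO_W\xrightarrow{\ \eta_i\ }\cK_i\to\omega_{L_i}(c_i)\boxtimes\cO_D(-2)\to0.
\]
The last term has no cohomology, since $\omega_{L_i}(c_i)\cong\cO_{\PP^1}(-1)$. So $[\xi\eta_i]\ne0$ in $H^2(\cK_i)$. This class is the image of the class of the cocycle $\pi(\alpha_i)$ under the connecting map. Hence $\pi(\alpha_i)$ generates
\[
H^1(\omega_{L_i}\boxtimes\cO_W)\cong H^1(\omega_T\boxtimes\cO_W)=H^1(\omega_T)\otimes H^0(\cO_W).
\]
By the K\"unneth formula, its product with $[\xi]$, in either order, is the same generator of $H^3(\omega_T\boxtimes\cO_W)$. We conclude by the bijectivity of $H^3(\pi)$.
\end{proof}

\begin{proposition}\label{prop:tau}
There is a twisting cochain $\tau$ on $Z$ whose restriction to $B$ is $\xi\otimes x$, and such that $\tau_0,\tau_1\in\sum_iC(\cN_i)\otimes\Lambda_i$.
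\end{proposition}

\begin{proof}
Lift $\xi$ to $\wt\xi\in C^2(\cO_Z)$. By Lemma~\ref{lem:Z}, the class $[d\wt\xi]$ generates $H^3(\cN)$. By Lemma~\ref{lem:massey}, we may rescale each pair $(\eta_i,\alpha_i)$ so that
\[
[\xi\alpha_i]=[\alpha_i\xi]=-[d\wt\xi].
\]
Put $h_i=-(xy_i+y_ix)\in\Lambda_i$ and
\[
\tau'=\wt\xi\otimes x+\sum_i(\eta_i\otimes y_i+\alpha_i\otimes h_i).
\]
We compute the curvature using $\cN^2=0$. The terms of \v Cech degree two are $\xi\eta_i\otimes(h_i+xy_i+y_ix)=0$, and there remains
\[
\kappa(\tau')=d\wt\xi\otimes x+\sum_i(\alpha_i\xi\otimes h_ix-\xi\alpha_i\otimes xh_i)+\wt\xi^{\,2}\otimes x^2\ \in\ C^{\ge3}(\cN)\otimes\Lambda.
\]
Since $h_ix-xh_i=x^2y_i-y_ix^2$, the component of \v Cech degree three has class
\[
[d\wt\xi]\otimes(x-x^2y+yx^2),
\]
which is zero by \eqref{eq:relations}. Apply Lemma~\ref{lem:correct} with $\fb=\cN\otimes\Lambda$, $\fb'=0$, and $s=3$. The correction changes neither $\tau'_0$, nor $\tau'_1$, nor the restriction to $B$.
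\end{proof}

Regard $W$ as a closed subscheme of $B$ by means of $\iota_1$, and let
\[
\varphi:\cO_w\longrightarrow\cI_w[1]
\]
be the morphism defined by the sequence $0\to\cI_w\to\cO_W\to\cO_w\to0$.

\begin{proposition}\label{prop:witness}
\begin{enumerate}
\item If $g:Z\to X$ is a morphism factoring through $\operatorname{Spec}H^0(\cO_Z)$, then $Rg_*\varphi=0$.
\item If $\tau$ is a twisting cochain on a nilpotent thickening of $B$ which restricts to $\xi\otimes x$ on $B$, then $\Phi_\tau(\varphi)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The object $Rg_*\cO_w$ is a sheaf in degree zero, and $Rg_*\cI_w[1]$ is a sheaf in degree one. This proves (1).

For (2), note that $\tau$ acts on cochains of $\cO_W$-modules as $\xi\otimes x$. Since $\xi$ vanishes at $w$, the element $1\otimes1\in\Phi_\tau(\cO_w)$ is a cocycle. The connecting map sends it to $\xi\otimes x\in\Phi_\tau(\cI_w)$. Suppose that $\xi\otimes x=(d+\xi\otimes x)b$ with $b\in C(\cI_w)\otimes\Lambda$. In \v Cech degree one we get $db_0=0$, so $b_0=0$ because $H^0(\cI_w)=0$. In \v Cech degree two we then get $db_1=\xi\otimes x$. This is impossible, as $[\xi]\ne0$ and $x\ne0$.
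\end{proof}

\subsection{Extension to a thickening}

To use $\tau$ on a variety, we need to extend it to an infinitesimal neighborhood. Fix an integer $N\ge1$ and an embedding $Z\subset M=\PP^m$ with ideal sheaf $I$. For a hypersurface $H\subset M$ with local equation $h$, consider the ring $\cO_M[I/h]\subset\cO_M[1/h]$ and its ideal $\fq$ generated by $I/h$. They do not depend on the choice of $h$. Put
\[
Z^+=\operatorname{Spec}_M\bigl(\cO_M[I/h]/\fq^N\bigr).
\]

\begin{proposition}\label{prop:extend}
For a general hypersurface $H$ of sufficiently large degree, $Z^+$ is a nilpotent thickening of $Z$, proper over $k$, and $\tau$ extends to a twisting cochain $\tau^+$ on $Z^+$.
\end{proposition}

\begin{proof}
\emph{Filtrations.} Put $\cO_N=\cO_M/I^N$, and let $\fn$ be the ideal of $B$, so that $\fn^2\subset I\subset\fn$. Define ideals of $\cO_N$ by $\fa_{2j}=I^j\cO_N$ and $\fa_{2j+1}=\fn I^j\cO_N$. Then $\fa_l\fa_{l'}\subset\fa_{l+l'}$ and $\fa_{2N}=0$.

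Let $J_0=\cO_N$. Let $J_1$ and $J_2$ be the ideals of sections of $\cO_N$ supported on $(T_1\cup T_2)\times W$ and on $(T_4\cup T_5)\times W$, respectively. These two ideals have disjoint supports, and $J_i=\cO_N$ near $L_i\times W$. Choose $H$ so that $h$ is a nonzerodivisor on every $\fa_l/\fa_{l+1}$, and so that the finitely many nonzero sheaves
\[
Q_{i,l}=\frac{J_i\cap\fa_l}{J_i\cap\fa_{l+1}}\bigl(\lfloor l/2\rfloor H\bigr)
\]
have no higher cohomology when $l\ge2$. This is possible by Serre vanishing.

Inside $\cO_N[1/h]$, put
\[
J_{i,l}^+=\sum_{j\ge l}(J_i\cap\fa_j)\,h^{-\lfloor j/2\rfloor}.
\]
The natural surjection $Q_{i,l}\to J_{i,l}^+/J_{i,l+1}^+$ becomes an isomorphism after inverting $h$. As $h$ is a nonzerodivisor on its source, it is an isomorphism. In particular, the graded pieces of $J^+_{i,\bullet}$ inject into those of $J^+_{0,\bullet}$. For $j<N$, the composite of the surjections
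\[
(I^j/I^{j+1})(jH)\to\fq^j/\fq^{j+1}\to J^+_{0,2j}/J^+_{0,2j+2}
\]
is bijective for the same reason. Hence $\cO_{Z^+}=J^+_{0,0}$, which is a coherent $\cO_M$-module. The nilpotent ideals $J^+_{0,1}$ and $J^+_{0,2}$ define $B$ and $Z$ in $Z^+$.

\emph{Extension.} Put
\[
\fg_l=J^+_{0,l}\otimes\Lambda^{<0}+J^+_{1,l}\otimes\Lambda_1+J^+_{2,l}\otimes\Lambda_2\ \subset\ \cO_{Z^+}\otimes\fm.
\]
Since $J^+_{1,0}$ and $J^+_{2,0}$ have disjoint supports, we have $\fg_l\fg_{l'}\subset\fg_{l+l'}$, and $\fg_l/\fg_{l+1}$ is a direct sum of copies of the sheaves $Q_{i,l}$. Moreover, $\fg_0/\fg_2$ injects into $\cO_Z\otimes\Lambda$.

For $i=1,2$, the image of $J^+_{i,1}$ in $\cO_Z$ contains $\cN_i$. By Proposition~\ref{prop:tau}, we can therefore lift $\tau$ to an element of $C(\fg_0)$ of total degree one whose components of \v Cech degree zero and one lie in $C(\fg_1)$. Its curvature lies in $C(\fg_2)$.

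By \eqref{eq:degree}, the algebra $\fg_0$ is concentrated in degrees at most one. Thus an element of $C(\fg_0)$ of total degree two has no component of \v Cech degree zero. Also $H^q(\fg_l/\fg_{l+1})=0$ for $q\ge1$ and $l\ge2$. We may therefore apply Lemma~\ref{lem:correct} with $\fb=\fg_l$, $\fb'=\fg_{l+1}$, and $s=1$, successively for $l=2,\dots,2N-1$. The result has curvature zero and restricts to $\tau$ on $Z$.
\end{proof}

\section{The Geometric Construction}\label{sec:geometry}

In this section $k$ has characteristic zero. Fix $n\ge4$, put $N=n+1$, and choose the embedding $Z\subset M=\PP^m$ with $m\ge n$. Let $\mu:\wt M\to M$ be a projective log resolution of $I$, and write $I\cO_{\wt M}=\cO(-E)$. The next lemma is the reason that dimension four can be reached.

\begin{lemma}\label{lem:vanishing}
We have $R\mu_*\cO(jE)=\cO_M$ for $0\le j\le m-4$, and $R\mu_*\cO(-E)=I$.
\end{lemma}

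\begin{proof}
The assertions are independent of the log resolution, by the projection formula, and can be checked \'etale locally over $\bar k$. By Lemma~\ref{lem:N}, locally
\[
\cO_Z\cong\cO_B[a,\epsilon]/(a^2,a\epsilon,\epsilon^2,\epsilon g),
\]
where $g$ is an equation of $S$. The curve $D$ lies in the smooth locus of $W$, and the points $c_i$ lie in the smooth locus of $T$. We may therefore assume that $M=\mathbb A^m$ and
\begin{equation}\label{eq:local}
I=\bigl(f;\ b_1b_2;\ a^2,a\epsilon,\epsilon^2,\epsilon g;\ z_1,\dots,z_r\bigr),\qquad f=v_1v_2(v_1+v_2).
\end{equation}
Here $v_i,b_i,a,\epsilon,z_i$ are distinct coordinates, and $g$ is a further coordinate or a product of two further coordinates. The generator $f$ is present only over the singular curve of $W$, the generator $b_1b_2$ only over the nodes of $T$, and the generators involving $\epsilon$ only along $S$.

\emph{The first assertion.} Exactly $m-3$ of the elements $f,b_1b_2,a^2,\epsilon g,z_1,\dots,z_r$ are present, and they involve disjoint sets of variables. The log canonical threshold of $f$ is $2/3$, that of $a^2$ is $1/2$, and that of each of the others is $1$. Thresholds of ideals in disjoint sets of variables add \cite[Section~4]{Mus02}, so
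\[
\operatorname{lct}(I)\ge m-3-\tfrac13-\tfrac12>m-4.
\]
For $0\le j\le m-4$, the multiplier ideal of $I^j$ is thus trivial. Local vanishing \cite[Theorem~9.4.1]{Laz04} gives $R\mu_*\cO(K_{\wt M/M}-jE)=\cO_M$, and Grothendieck duality gives $R\mu_*\cO(jE)=\cO_M$.

\emph{The second assertion.} Let $J$ be the monomial ideal generated by the elements of \eqref{eq:local} other than $f$. For a monomial $\mathbf m$, let $t(\mathbf m)$ be the largest $t\in[0,1]$ such that the exponent of $\mathbf m$ is coordinatewise at least $t$ times a point of the Newton polyhedron of $J$. Then $t(\mathbf m)=1$ for $\mathbf m\in J$. We claim that
\begin{equation}\label{eq:half}
t(\mathbf m)\le\tfrac12\qquad\text{for }\mathbf m\notin J.
\end{equation}
Give weight $1$ to each $z_i$ and to one of $b_1,b_2$ not dividing $\mathbf m$, and give weight $1/2$ to $a$. If $\epsilon\nmid\mathbf m$, give weight $1$ to $\epsilon$. If $\epsilon\mid\mathbf m$, give weight $1/2$ to $\epsilon$ and to a variable of $g$ not dividing $\mathbf m$. Give weight zero to all other variables. Every generator of $J$ then has weight at least $1$, while $\mathbf m$ has weight at most $1/2$. This proves \eqref{eq:half}.

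Recall that the derived pushforward of the inverse image of a monomial ideal from a log resolution is the integral closure of that ideal, which is spanned by the monomials in its Newton polyhedron. This follows from Demazure vanishing on a toric log resolution \cite[Theorem~9.2.3]{CLS11}. If $f$ is absent, then $I=J$ is integrally closed by \eqref{eq:half}, and we are done.

If $f$ is present, let $\sigma:\Sigma\to\mathbb A^2$ be the blow-up of the origin of the $(v_1,v_2)$-plane, with exceptional curve $e$. The divisor $F$ of $\sigma^*f$ is $3e$ plus three disjoint reduced lines transversal to $e$. So the inverse image of $I$ on $\Sigma\times\mathbb A^{m-2}$ is locally monomial. We may assume that $\mu$ factors through $\Sigma\times\mathbb A^{m-2}$. The derived pushforward of $\cO(-E)$ to this variety is then
\[
\bigoplus_{\mathbf m}\cO_\Sigma\bigl(-\lceil(1-t(\mathbf m))F\rceil\bigr)\,\mathbf m,
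\]
where $\mathbf m$ runs over the monomials on $\mathbb A^{m-2}$. For $\mathbf m\in J$, the coefficient is $\cO_\Sigma$. For $\mathbf m\notin J$, it is $\cO_\Sigma(-F)$ or $\cO_\Sigma(-F+e)$ by \eqref{eq:half}, and $R\sigma_*$ sends both to the ideal $(f)$. Hence $R\mu_*\cO(-E)=(f)+J=I$.
\end{proof}

\begin{lemma}\label{lem:P}
There are a smooth projective variety $P_1$ of dimension $n$ and a morphism $P_1\to M$ such that the inverse image of $Z$ is a divisor $Z_1$ with simple normal crossing support, and $q_1:Z_1\to Z$ satisfies $Rq_{1*}\cO_{Z_1}=\cO_Z$.
\end{lemma}

\begin{proof}
For $d\gg0$, the line bundle $\mu^*\cO_M(d)\otimes\cO(-E)$ is globally generated and defines a birational morphism onto its image. Let $P_1\subset\wt M$ be the common zero locus of $m-n$ general sections. By Bertini's theorems, $P_1$ is smooth and irreducible, and $Z_1=E\cap P_1$ is a divisor with simple normal crossing support.

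The $j$th term of the Koszul resolution of $\cO_{Z_1}$ on $E$ is a sum of copies of $\cO_E(jE)\otimes\mu^*\cO_M(-jd)$, where $0\le j\le m-n\le m-4$. By Lemma~\ref{lem:vanishing}, we have $R\mu_*\cO_E=\cO_Z$ and $R\mu_*\cO_E(jE)=0$ for $1\le j\le m-4$. The assertion follows.
\end{proof}

We use the following modification twice; compare \cite[Section~3]{Kol14}. Let $P$ be a smooth projective variety and $\Delta$ an effective divisor on it. Let $H$ be a smooth divisor having no component in common with $\Delta$, such that $\Delta+H$ has simple normal crossing support. Let $P'$ be the blow-up of the ideal $\cO(-\Delta)+\cO(-H)$. If $\delta$ and $h$ are local equations of $\Delta$ and $H$, then $P'$ has the two charts
\[
\{\delta=th\}\qquad\text{and}\qquad\{h=s\delta\}.
\]
The second chart is smooth. The first is \'etale locally a normal toric variety, so it has rational singularities. The Cartier divisor $\Delta'=\{t=0\}$ is the complement of the second chart. It maps isomorphically onto $\Delta$, and its conormal bundle is $\cO(H-\Delta)|_\Delta$.

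Let $\wt P\to P'$ be a projective log resolution of $(P',\Delta')$, and let $\wt\Delta$ be the pullback of $\Delta'$. We call $(\wt P,\wt\Delta)$ a \emph{modification of $(P,\Delta)$ along $H$}. By rationality and the projection formula, the derived pushforward of $\cO_{\wt\Delta}$ to $\Delta$ is $\cO_\Delta$. Near $\wt\Delta$, the function $\delta/h$ is a local equation of $\wt\Delta$.

\begin{proposition}\label{prop:geometry}
There are a normal projective variety $X$ of dimension $n$, a point $o\in X$, a projective resolution $p:Y\to X$, and an effective divisor $\wt Z\subset Y$ with support $p^{-1}(o)$, such that
\begin{enumerate}
\item $X\setminus\{o\}$ is smooth and $Rp_*\cO_Y=\cO_X$;
\item there are an affine neighborhood $X^\circ$ of $o$ and functions $u_1,\dots,u_n$ on $X^\circ$ which generate $\cO(-\wt Z)$ on $Y^\circ=p^{-1}(X^\circ)$;
\item there is a morphism $q:\wt Z\to Z$ with $Rq_*\cO_{\wt Z}=\cO_Z$;
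\item $q$ extends to a morphism $q^+:N\wt Z\to Z^+$, for some $Z^+$ as in Proposition~\ref{prop:extend}.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $H\subset M$ as in Proposition~\ref{prop:extend}, general enough that its pullback to $P_1$ is smooth and transversal to the strata of $Z_1$. Let $(P_2,Z_2)$ be a modification of $(P_1,Z_1)$ along this pullback. Near $Z_2$, the elements of $I/h$ are regular functions lying in $\cO(-Z_2)$. This gives a morphism $NZ_2\to Z^+$ extending $Z_2\to Z$. By Lemmas~\ref{lem:Z} and~\ref{lem:P}, the scheme $Z_2$ is connected and $H^i(\cO_{Z_2})=0$ for $i>0$.

Choose a very ample line bundle $L$ on $P_2$ such that $L(Z_2)$ is very ample and $H^i(Z_2,L^j)=0$ for all $i,j>0$. Let $(Y,\wt Z)$ be a modification of $(P_2,Z_2)$ along a general member of $|L(Z_2)|$. Composing with $\wt Z\to Z_2$ and $N\wt Z\to NZ_2$, we obtain (3) and (4).

Let $P'$, $\Delta'$, $\delta$, and $h$ now refer to this second modification, and let $s_1,\dots,s_r$ be a basis of $H^0(L)$. Then
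\[
(h:\delta s_1:\dots:\delta s_r)
\]
defines a morphism $P'\to\PP^r$. On the first chart it is $(1:ts_1:\dots:ts_r)$. On the second chart it is $(s:s_1:\dots:s_r)$. So $\Delta'$ is the scheme-theoretic fiber over $(1:0:\dots:0)$, and the morphism is an immersion on $P'\setminus\Delta'$. Let $P'\to X$ be the Stein factorization, and let $o$ be the image of $\Delta'$. Then $X$ is normal and projective, and $X\setminus\{o\}\cong P'\setminus\Delta'$ is smooth.

The conormal bundle of $\Delta'\cong Z_2$ is $L|_{Z_2}$. Hence $H^i(\cO_{j\Delta'})=0$ for all $i,j>0$, and the higher direct images of $\cO_{P'}$ on $X$ vanish by the theorem on formal functions. Since $P'$ has rational singularities, the composite $p:Y\to P'\to X$ satisfies (1).

The affine coordinates centered at $(1:0:\dots:0)$ generate the invertible ideal of $\Delta'$ near $\Delta'$. As $\dim\Delta'=n-1$, so do $n$ general linear combinations of them. By properness, they generate it over an affine neighborhood of $o$. This proves (2).
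\end{proof}

\section{Proof of the Main Theorems}

An exact functor which is full and kills no nonzero object is faithful; see for instance \cite[Lemma~2.2]{Lan26}. In both theorems, it therefore suffices to show that $\overline{Rp_*}$ is not faithful. We start with the relative statement.

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
Let $p:Z\to X=\operatorname{Spec}H^0(\cO_Z)$. By Lemma~\ref{lem:Z}, $X$ is as stated, $p$ is projective, and $Rp_*\cO_Z=\cO_X$. Let $\tau$ be as in Proposition~\ref{prop:tau}. By Proposition~\ref{prop:nakayama}, $\Phi_\tau$ factors through $D^b(Z)/\Ker(Rp_*)$. By Proposition~\ref{prop:witness}, $\varphi$ is nonzero in this quotient, while $Rp_*\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p:Y\to X$ from Proposition~\ref{prop:geometry}. Then $X$ has rational singularities and is smooth away from $o$. Write $j:\wt Z\to Y$ for the inclusion.

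\emph{A functor killing the kernel.}
Put $\cI=\cO_{Y^\circ}(-\wt Z)$. Let $K$ be the Koszul complex of $u_1,\dots,u_n$ on $Y^\circ$, and let $K'\subset K$ be the subcomplex with terms
\[
(K')^{-i}=\textstyle\bigwedge^ik^n\otimes\cI^{\,n+1-i},\qquad0\le i\le n.
\]
This is the complex used in the proof of Skoda's theorem \cite[Section~9.6]{Laz04}. It is a twist of the Koszul complex of the surjection $\cO^n\to\cI$ onto a line bundle, so it is acyclic. Thus $K\to\overline K=K/K'$ is a quasi-isomorphism. Since $N=n+1$, the terms of $\overline K$ are $\cO_{N\wt Z}$-modules.

Represent $F\in D^b(Y)$ by a bounded complex $F^\bullet$ of vector bundles, and put
\[
\Psi(F)=F^\bullet|_{Y^\circ}\otimes\overline K\in D^b(N\wt Z).
\]
This defines an exact functor. Since $K$ is the pullback of a Koszul complex $K_X$ on $X^\circ$, the projection formula gives
\[
R\Gamma(N\wt Z,\Psi F)\simeq R\Gamma(Y^\circ,F\otimes K)\simeq R\Gamma(X^\circ,Rp_*F\otimes K_X).
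\]
This vanishes if $Rp_*F=0$. Let $\tau^+$ be as in Proposition~\ref{prop:extend}. By Proposition~\ref{prop:nakayama}, the exact functor
\[
\Theta=\Phi_{\tau^+}\circ Rq^+_*\circ\Psi:D^b(Y)\longrightarrow D(k)
\]
kills $\Ker(Rp_*)$.

\emph{A morphism which survives.}
Let $G$ be a bounded complex of coherent sheaves on $\wt Z$, and let $F^\bullet\to j_*G$ be a locally free resolution. Since $K'\subset\cI K$ and $\cI$ annihilates $G$, the underived tensor products satisfy
\[
G\otimes_{\cO_Y}\overline K=G\otimes_{\cO_Y}K=\bigoplus_i\textstyle\bigwedge^ik^n\otimes G[i].
\]
The map $F^\bullet\otimes\overline K\to G\otimes\overline K$ of complexes of $\cO_{N\wt Z}$-modules is a quasi-isomorphism, because $F^\bullet\otimes K$ maps quasi-isomorphically to both sides. Hence $G$ is a direct summand of $\Psi(j_*G)$ in $D^b(N\wt Z)$, naturally in $G$. As $q^+$ extends $q$, the functor $\Phi_{\tau^+}\circ Rq_*$ is a direct summand of $\Theta\circ j_*$.

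By Lemma~\ref{lem:morphism}, there is a morphism $\wt\varphi$ in $D^b(\wt Z)$ with $Rq_*\wt\varphi\cong\varphi\oplus0$. Then $\Phi_{\tau^+}(\varphi)$ is a direct summand of $\Theta(j_*\wt\varphi)$, and it is nonzero by Proposition~\ref{prop:witness}(2). Therefore $j_*\wt\varphi$ is nonzero in $D^b(Y)/\Ker(Rp_*)$.

On the other hand, $pj$ maps $\wt Z$ into the affine scheme $X^\circ$, and $H^0(\cO_{\wt Z})=H^0(\cO_Z)$. So $pj=gq$ for a morphism $g:Z\to X$ factoring through $\operatorname{Spec}H^0(\cO_Z)$. By Proposition~\ref{prop:witness}(1),
\[
Rp_*(j_*\wt\varphi)\cong Rg_*\varphi\oplus0=0.
\]
Thus $\overline{Rp_*}$ is not faithful.

\emph{Other resolutions.}
Let $r:Y_2\to Y_1$ be a morphism between two resolutions of $X$. Since $Y_1$ is smooth, $Lr^*$ preserves boundedness, and $Rr_*Lr^*\simeq\mathrm{id}$. The cones of the counit $Lr^*Rr_*\to\mathrm{id}$ are killed by $Rr_*$. Hence $Lr^*$ and $Rr_*$ induce inverse equivalences between the two Verdier quotients, compatible with the functors to $D^b(X)$. Any two resolutions are dominated by a third, so $\overline{Rp_*}$ fails to be faithful for every resolution. In particular, the identity of $X$ is not a resolution, and $o$ is a singular point.
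\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By \cite[Theorem~1.4]{Lan26}, which extends the main theorem of \cite{SS26}, $\overline{Rp_*}$ is an equivalence whenever $p$ is a proper morphism of noetherian schemes with $\cO_X\xrightarrow{\sim}Rp_*\cO_Y$ and fibers of dimension at most two. A resolution of a variety of dimension at most three has such fibers. The converse implications are Theorems~\ref{thm:main} and~\ref{thm:relative}.
\end{proof}

\end{document}
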